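\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\La}{\Lambda}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ch}{char}

\begin{document}

\title[Cohomological Hasse principle and Berkovich spaces]{Cohomological Hasse principle and Berkovich spaces for singular schemes}
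\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the Kato homology, with arbitrary finite coefficients $\Z/n$, of any separated scheme of finite type over a finite field, a Hilbertian field or the integers of a local field with the Borel--Moore homology of its Berkovich space. The scheme need not be regular or proper, and resolution of singularities is not used. It follows that the cohomological Hasse principle holds for proper schemes with possibly wild quotient singularities, over these bases and over number rings. For finitely generated fields this settles the case of finite coefficients left open by Kerz and Saito.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $C$ be a smooth projective curve over a finite field, with function field $F$. The Hasse principle for the Brauer group and the reciprocity law give an exact sequence
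\[
0\to\Br(F)[n]\to\bigoplus_{x\in C_{(0)}}\Z/n\to\Z/n\to0 .
\]
The absolute values on the residue fields of $C$ form a tree with one branch for each closed point. The sequence says that $\Br(F)[n]$ is the first Borel--Moore homology group of this tree with its end points removed. We prove the corresponding statement in all dimensions.

Let $X$ be separated and of finite type over a finite field, or over the ring of integers of a local field or a number field. Kato \cite{K} attached to $X$ a complex
\[
KC(X,\Z/n):\quad\cdots\to\bigoplus_{x\in X_{(a)}}H^{a+1}(x,\Z/n(a))\to\cdots\to\bigoplus_{x\in X_{(0)}}H^1(x,\Z/n),
\]
where $X_{(a)}$ is the set of points of dimension $a$. Its homology is the Kato homology $KH_a(X,\Z/n)$. For a variety $Y$ over a local or global field there is a similar complex $KC^{(1)}(Y,\Z/n)$ made of the groups $H^{a+2}(x,\Z/n(a+1))$. If $X$ lies over a dense open $U\subset\Spec\cO_K$, with $K$ a number field, then $KH_a(X/U,\Z/n)$ denotes the homology of the cone of
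\[
KC(X,\Z/n)[1]\to\bigoplus_{v\notin U}KC^{(1)}(X_{K_v},\Z/n).
\]
Here $v$ runs over places of $K$, and $[1]$ lowers degrees by one.

\begin{conj}[Kato]\label{conj}
Let $X$ be regular.
\begin{enumerate}
\item If $X$ is proper over a finite field, then $KH_a(X,\Z/n)=0$ for $a>0$.
\item If $X$ is proper and flat over the integers of a local field, then $KH_a(X,\Z/n)=0$ for all $a$.
\item If $X$ is proper and flat over $U$, then $KH_a(X/U,\Z/n)=0$ for $a>0$.
\end{enumerate}
\end{conj}

Kerz and Saito \cite{KS1} proved this when $n$ is invertible on the base. They also studied a Kato complex over an arbitrary field $k$, in which a point $x\in X_{(a)}$ contributes
\[
\varinjlim_V\ \Hom\bigl(H^a_c(V,\Z/n),\Q/\Z\bigr),
\]
with $V$ running over the dense open subsets of $\overline{\{x\}}$. For finite $k$ this is the complex above. For a number field it is, by Jannsen \cite{J}, the cokernel of the local-global map on $KC^{(1)}$. We keep the notation $KH_a$ for its homology.

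Our bases are a field $k$ and the ring of integers $\cO_K$ of a non-archimedean local field with uniformizer $\pi$. The Berkovich space $X^\an$ consists of the pairs of a point $x\in X$ and an absolute value on its residue field. The absolute value is required to be trivial on $k$ in the first case, and to satisfy $|\cO_K|\le1$ and $|\pi|<1$ in the second. We write
\[
BH_a(X,\Z/n)=\Hom\bigl(H^a_c(X^\an,\Z/n),\Q/\Z\bigr)
\]
for the Borel--Moore homology of the topological space $X^\an$.

\begin{theo}[Theorem \ref{main}]\label{A}
Let $S$ be the spectrum of a finite field, of a Hilbertian field, or of the ring of integers of a local field. For every separated $S$-scheme $X$ of finite type, every $n>0$ and every $a$ there is a natural isomorphism of finite groups
\[
KH_a(X,\Z/n)\simeq BH_a(X,\Z/n).
\]
\end{theo}

We say that $X$ has \emph{quotient singularities} if it has an \'etale covering by schemes $Y/G$, where $Y$ is regular, affine and of finite type over the base, and $G$ is a finite group of any order acting over the base.

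\begin{theo}\label{B}
Let $S$ be as in Theorem \ref{A}, and let $X$ be connected and proper over $S$ with quotient singularities. If $X$ lies over the closed point of $S$, then $KH_0(X,\Z/n)=\Z/n$ and $KH_a(X,\Z/n)=0$ for $a>0$. Otherwise $KH_a(X,\Z/n)=0$ for all $a$.
\end{theo}

\begin{theo}\label{C}
Let $K$ be a number field and let $X$ be separated and of finite type over a dense open $U\subset\Spec\cO_K$. With coefficients $\Z/n$ there is a long exact sequence of finite groups
\[
\cdots\to\bigoplus_{v}BH_{a+1}(X_{\cO_v})\to BH_a(X_K)\to KH_a(X/U)\to\bigoplus_{v}BH_a(X_{\cO_v})\to\cdots,
\]
where $\cO_v$ runs over the completed local rings of $U$ at closed points and $K$ carries the trivial absolute value. If $X$ is proper and flat over $U$ with quotient singularities, then $KH_a(X/U,\Z/n)=0$ for $a>0$.
\end{theo}

Conjecture \ref{conj}, for all $n$, is the regular case of these two theorems.

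We compare this with earlier work. Kato \cite{K} proved his conjectures in dimension two. Jannsen and Saito \cite{JS1}, \cite{JS2}, \cite{J} related Kato homology to configuration complexes, in low degrees or assuming resolution of singularities. Over a finite field, \cite[Theorem 8.1]{KS1} gives the $p$-part in degrees $a\le4$ for projective $X$. For the open questions on the $p$-part over local fields see the survey \cite{Lu}. Quotient singularities are studied in \cite{KS2} through weight homology, whose construction needs resolution or coefficients prime to $p$. Resolution in positive characteristic has recently been announced \cite{Ti}; nothing here depends on it.

Over a finitely generated field, \cite[Theorem 8.2]{KS1} proves the Hasse principle for smooth proper varieties with divisible coefficients prime to the characteristic. Its authors point out that the case of finite coefficients is not known beyond global fields. Theorem \ref{B} settles it, since infinite finitely generated fields are Hilbertian. The theorem also covers $\mathbb C(t)$ and $\Q^{\mathrm{ab}}$, where the weight argument of \cite{KS1} does not apply. Some condition on the field is needed: over an algebraically closed field, $KH_1$ of a smooth projective curve is the $n$-torsion of its Jacobian. We do not determine the exact class of fields for which Theorem \ref{A} holds. Finally, a rational precursor of Theorem \ref{A} is the theorem of Berkovich \cite{Be2} on the Galois invariants of $\ell$-adic cohomology.

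The proof runs as follows. In Section \ref{local} we show that Theorem \ref{B} holds for $BH$. For ramified regular local rings of mixed characteristic this uses a contraction built from Witt vectors and tilting. In Section \ref{pairs} we replace the quotient $X/G$ of a Galois alteration by the regular scheme $(X\times E)/G$, where $E$ is a curve with free $G$-action. Both have the same configuration complex, so the degree of the alteration plays no role. Hypersurface sections then show that $BH$ is computed by a complex of the same shape as Kato's, and in Section \ref{comparison} we construct a map between the two complexes. Section \ref{lefschetz} treats this map on complements of ample normal crossing divisors, following the Lefschetz condition of \cite{JS2} and \cite{KS1}. Over Hilbertian fields the monodromy of the generic hypersurface takes the place of weights. The theorems are deduced in the last two sections.

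\section{Homology Theories}\label{homology}

We work over one of the following bases.
\begin{itemize}
\item[\textbf{(H)}] $S=\Spec k$, where $k$ is perfect and every connected finite \'etale cover of a dense open subset of an affine space over $k$ has a connected fibre over some rational point.
\item[\textbf{(A)}] $S=\Spec\cO_K$, where $K$ is a non-archimedean local field with residue field $k$.
\end{itemize}
This suffices for Theorem \ref{A}. The perfection of a Hilbertian field satisfies (H) \cite[Chapters 12 and 13]{FJ}, and passing to the perfection changes neither side of the theorem. A finite field is the residue field of a local field.

Put $p=\ch k$. Fix a prime $\ell$, possibly equal to $p$, and write $\La=\La_n=\Z/\ell^n$. Coefficients are $\La$ unless indicated. Let $\cC_S$ be the category of separated $S$-schemes of finite type. As in \cite{KS1}, the dimension of an integral $X\in\cC_S$ with function field $F$ is $\mathrm{trdeg}_kF$ if $X$ lies over $k$, and $\mathrm{trdeg}_KF+1$ otherwise. We call this also the dimension of $F$, and we call $X$ a model of $F$. For a homology theory $h$ we put $h_a(F)=\varinjlim h_a(U)$, the limit being over the dense open subsets of a model.

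In case (H) we put $H_a(X)=\Hom(H^a_c(X,\La),\Q/\Z)$, which is a homology theory \cite[Example 1.6]{KS1}. In case (A) we put
\[
H_a(X)=H^{2d+1-a}(X,\La(d))
\]
for regular $X$ of pure dimension $d$. Here $\La(d)=\mu_{\ell^n}^{\otimes d}$ if $\ell$ is invertible on $X$, and $\La(d)=W_n\Omega^d_{X,\log}[-d]$ if $\ell=0$ on $X$. If $\ch K=0$, both are special cases of the general definition $\La(d)=Rf^!\La(1)[2-2d]$, where $f:X\to S$ and $\La(1)=\mathbb G_m\otimes^L\La[-1]$. For $X$ over $k$ the group $H_a(X)$ is again dual to $H^a_c(X,\La)$.

We use the following facts from \cite[Section 1]{KS1}, \cite{JSS} and \cite{Sh}.
\begin{itemize}
\item[(E1)] The Kato complex has the terms $\bigoplus_{x\in X_{(a)}}H_a(k(x))$ and is covariant for proper maps.
\item[(E2)] A regular divisor $Y$ in a regular $X$ of dimension $d$ gives exact sequences
\[
H_a(Y)\to H_a(X)\to H_a(X-Y)\to H_{a-1}(Y)\to H_{a-1}(X).
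\]
The restrictions $H_d(X)\to KH_d(X)$ commute with the boundary maps up to sign.
\item[(E3)] If $U$ is affine of dimension $d$, and smooth over $k$ or over a finite extension of $K$, then $H_a(U)=0$ for $a<d$.
\end{itemize}
In case (A), the groups $H_d(U)$ of regular $d$-dimensional schemes over $k$ or $K$ also have pullbacks, and norms for finite flat maps. In characteristic $\ell$ the norms and residues are induced by those of Milnor $K$-theory through the Gersten resolution, so the covariance in (E1) comes from \cite{K2}.

\begin{lem}\label{insep}
Let $F'/F$ be a finite purely inseparable extension of function fields of dimension $d$. Then the pushforward $H_d(F')\to H_d(F)$ is bijective.
\end{lem}
\begin{proof}
Only case (A) with $\ell=\ch F$ needs an argument. Using towers $F\subset F'\subset F^{1/q}\subset F'^{1/q}$, we reduce to $F'=F^{1/p}$. This extension has degree $p^d$, and $K^M_d(F)$ has no $p$-torsion \cite{Iz}. Hence the norm of $\{b_1^{1/p},\dots,b_d^{1/p}\}$ is $\{b_1,\dots,b_d\}$. The same holds over finite separable extensions of $F$, so the norm is an isomorphism on the \'etale sheaf $W_n\Omega^d_{\log}=K^M_d/p^n$.
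\end{proof}

We turn to $X^\an$, for which we refer to \cite{Be1} and \cite{LeP}. On an affine scheme its points are multiplicative seminorms, with the topology of pointwise convergence. It is locally compact, Hausdorff and of finite cohomological dimension. In case (A) it is second countable, and the generic fibre contributes the product of its usual Berkovich space with $(0,1)$. The functor $X\mapsto X^\an$ preserves open immersions, closed immersions, proper maps and quotients by finite groups, and it turns universal homeomorphisms into homeomorphisms. So $BH$ is a homology theory in the sense of \cite[Definition 1.1]{KS1}. Maps of coefficients act on it by duality, and we put $BH_a(X,\Z_\ell)=\varprojlim_nBH_a(X,\La_n)$.

Let a finite group $G$ act on a locally compact space $T$, with quotient map $q$. Summation over $G$ defines a transfer $q_*\La\to\La$. Consequently a $G$-invariant Borel--Moore class on $T$ which vanishes on $T/G$ is killed by $|G|$. The next lemma is the classical argument of Smith and Floyd \cite[II.19]{Br}.

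\begin{lem}\label{smith}
Let $\Psi^*$ be a $\delta$-functor on sheaves of $\F_\ell$-vector spaces on $T/G$ which vanishes in large degrees. If $\Psi^*(q_*\F_\ell)=0$, then $\Psi^*(\F_\ell)=0$.
\end{lem}
\begin{proof}
By transfer we may replace $G$ by a Sylow $\ell$-subgroup. Direct images along finite maps are exact, so we may further assume that $G=\langle g\rangle$ has order $\ell$. Put $\cF=q_*\F_\ell$, $\sigma=1-g$ and $\tau=\sigma^{\ell-1}$, and let $\mathcal G$ be the constant sheaf on the fixed locus. One checks on stalks that the sequences
\begin{gather*}
0\to\tau\cF\to\cF\to\sigma\cF\oplus\mathcal G\to0,\qquad
0\to\sigma\cF\to\cF\to\tau\cF\oplus\mathcal G\to0,\\
0\to\tau\cF\to\F_\ell\to\mathcal G\to0
\end{gather*}
are exact. By descending induction on the degree, the first two show that $\Psi^*$ kills $\sigma\cF$, $\tau\cF$ and $\mathcal G$. The third gives the lemma.
\end{proof}

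\begin{lem}\label{birational}
In case (A), let $U$ and $U'$ be integral, quasi-projective and smooth over finite extensions of $K$. Let $U'\to U$ be proper, surjective and invariant under a finite group $G$. If $f:U'/G\to U$ is generically radicial, then $BH_*(U'/G)\simeq BH_*(U)$.
\end{lem}
\begin{proof}
Let $Z\subset U$ be closed and nowhere dense, with complement $j$. We claim that $\La=Rj_*\La$ on $U^\an$. We may assume that $U$ is affine with \'etale coordinates. Let $g\mapsto\sum\partial_Ig\,z^I$ be the Taylor expansion, and let $\Omega\subset U^\an$ be open and relatively compact. By the implicit function theorem these series converge uniformly on $\overline\Omega$ for $|z|\le\varepsilon$, where $\varepsilon>0$ is independent of $g$. Thus
\[
v_r(g)=\max_Iv(\partial_Ig)\,r^{|I|}\qquad(v\in\overline\Omega,\ 0\le r\le\varepsilon)
\]
is a point of $U^\an$ depending continuously on $(v,r)$. It lies outside $Z^\an$ for $r>0$. As $\Omega$ is paracompact, there is a continuous $\delta:\Omega\to(0,\varepsilon]$ with $v_r\in\Omega$ for $r\le\delta(v)$. The homotopy $v_{s\delta(v)}$ shows that $\Omega-Z^\an\to\Omega$ is a homotopy equivalence, which proves the claim.

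The claim holds on $U'$ too. It passes to $U'/G$ by Lemma \ref{smith}, applied to cohomology with supports on open subsets. Now choose $Z$ such that $f$ is a universal homeomorphism over $U-Z$. Then $Rf_*\La=Rj_*\La=\La$.
\end{proof}

\section{Valuations on Regular Local Rings}\label{local}

For a complete noetherian local ring $R$, let $D(R)$ be the space of multiplicative seminorms which are $\le1$ on $R$ and $<1$ on $\fm_R$. The maximum on $\fm_R$ is a proper map $D(R)\to[0,1)$. Its fibre over $0$ is a point. Fix $\rho\in(0,1)$ and let $L(R)$ be the fibre over $\rho$.

\begin{theo}\label{link}
Let $R$ be a complete regular local ring of dimension $d>0$ with residue field $\kappa$. Assume that $R$ contains a field or that $\kappa$ is finitely generated over $\F_p$. Then $L(R)$ is contractible.
\end{theo}
\begin{proof}
Put $B_0=\kappa[[x_1,\dots,x_d]]$ and $B=B_0[[z_1,\dots,z_N]]$. For $\beta\in L(B_0)$ and $0\le r\le\rho$ the formula
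\[
\beta_r\Bigl(\sum a_Iz^I\Bigr)=\max_I\beta(a_I)\,r^{|I|}
\]
defines a point of $D(B)$ which depends continuously on $(\beta,r)$. If $R$ contains a field, then $R=B_0$. Taking $N=d$ and composing $\beta_r$ with $x_i\mapsto x_i+z_i$, we contract $L(R)$ to the point $\rho^{\mathrm{ord}}$. This is the homotopy of Berkovich \cite{Be1}; see also \cite{Th}. From now on $R$ has mixed characteristic.

\smallskip
\emph{Step 1: Witt vectors.} Write $R=A/(\xi)$, where $A=C[[x_1,\dots,x_d]]$ for a Cohen ring $C$, and $\xi\equiv p$ modulo $(x_1,\dots,x_d)$. Thus $B_0=A/p$. Let $x_{d+1},\dots,x_N\in C$ lift a separating transcendence basis of $\kappa$. Then $A$ is a completed local ring of an \'etale $\Z[x_1,\dots,x_N]$-algebra, and Hensel's lemma gives:
\begin{itemize}
\item[$(*)$] Let $A'$ be a local ring which is an inverse limit of quotients with nil maximal ideals. Local homomorphisms $A\to A'$ inducing a given map of residue fields correspond bijectively to lifts of the residues of $x_1,\dots,x_N$.
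\end{itemize}
In particular there is a local homomorphism $\Phi:A\to W(B)$ with $\Phi(x_i)=[x_i]+[z_i]$. The image of $\Phi(\xi)$ in $W(\kappa)$ is $p$. So in $W(B_{\mathrm{perf}})$ we have $\Phi(\xi)=[\xi_0]+pu$ with $\xi_0\in\fm_B$ and $u$ a unit.

A \emph{test ring} is the valuation ring $O$ of a complete algebraically closed field of characteristic $p$ with value group $\mathbb R_{>0}$. An element $[a]+pw\in W(O)$ is \emph{primitive} if $|a|<1$ and $w$ is a unit. If one primitive element divides another, they generate the same ideal. We use the tilting correspondence \cite[Section 2.2]{FF} in the following form. The quotient of $W(O)$ by a primitive element is the valuation ring of a complete algebraically closed field. Each of its elements is the class of some $[a]$, and has absolute value $|a|$. Conversely, every complete algebraically closed field with $|p|<1$ and value group $\mathbb R_{>0}$ arises in this way from its tilt, functorially.

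For a local homomorphism $\iota:B\to O$ put $\psi_\iota=W(\iota)\circ\Phi$. Then $\psi_\iota(\xi)$ is primitive, and the map $R\to W(O)/\psi_\iota(\xi)$ defines a seminorm $|\cdot|_\iota$ on $R$.

\smallskip
\emph{Step 2: Continuity.} Let $\Delta\subset D(B)$ be the set of seminorms which are $\le\rho$ on $\fm_B$. Every $\alpha\in\Delta$ is induced by some $\iota$. We claim that $\alpha^\sharp=|\cdot|_\iota$ depends only on $\alpha$, and that $\alpha\mapsto\alpha^\sharp$ is continuous and preserves the pointwise order. The argument is Kedlaya's approximation procedure \cite[Section 5]{Ke2}.

For $w=[w_0]+pw'$ in $W(B_{\mathrm{perf}})$ or $W(O)$, put $Tw=[w_0]-[\xi_0]u^{-1}w'$. This is congruent to $w$ modulo $\Phi(\xi)$. The operator $T$ preserves units, and $T([a]w)=[a]Tw$. Choose $\varpi\in O$ with $|\varpi|=\rho$, so that $\varpi$ divides $\xi_0$. If $|w_0|\le\rho$, then $Tw\in[\varpi]W(O)$. Otherwise $Tw$ is $[w_0]$ times a unit. By induction, $T^jw$ either lies in $[\varpi^j]W(O)$ or is a Teichm\"uller element times a unit. For $g\in A$, let $g_j\in B_{\mathrm{perf}}$ be the reduction of $T^j\Phi(g)$ modulo $p$. We obtain
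\[
\max(|g|_\iota,\rho^j)=\max(\alpha(g_j),\rho^j).
\]
So $|g|_\iota$ is the uniform limit of the functions $\alpha(g_j)$, and the claim follows.

\smallskip
\emph{Step 3: The homotopy.} Put $h(\beta,r)=(\beta_r)^\sharp$, and let $\iota$ induce $\beta_r$. For $i\le d$ the element $[x_i]+[z_i]\in W(O)$ is a unit times $[x_i]$ or $[z_i]$, whichever is larger. This holds also when $\beta(x_i)=r>0$, because then $\beta_r(x_i+z_i)=r$. Hence $h(\beta,r)(x_i)=\max(\beta(x_i),r)$, and $h$ is a continuous map $L(B_0)\times[0,\rho]\to L(R)$.

Take $r=\rho$. An element of $R$ of order $j$ lifts to $P(x_1,\dots,x_d)$, where $P$ is a form of degree $j$ over $A$ with non-zero reduction $\bar P$ over $\kappa$. Its image in $W(O)$ is $[\varpi]^j$ times an element with the same residue as $\bar P(x+z)/\varpi^j$. This residue is non-zero, since $\beta_\rho(\bar P(x+z))=\rho^j$. So $h(\beta,\rho)=\rho^{\mathrm{ord}}$ for all $\beta$.

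The map $h(-,0):L(B_0)\to L(R)$ is surjective. Indeed, a point of $L(R)$ is induced by a map from $R$ to the quotient of some $W(O)$ by a primitive element. Write the image of $x_i$ as $[a_i]$ for $1\le i\le N$. By $(*)$ there is $\iota:B\to O$ with $\iota(x_i)=a_i$ and $\iota(z_i)=0$, and $\psi_\iota$ lifts the given map. Then $\psi_\iota(\xi)$ generates the given primitive ideal, so $|\cdot|_\iota$ is the given point.

\smallskip
\emph{Step 4: Descent.} All these spaces are compact Hausdorff. It therefore remains to show that $h(\beta,0)=h(\beta',0)$ implies $h(\beta,r)=h(\beta',r)$ for $r>0$.

Choose $\iota_0$ and $\iota_0'$ which kill the $z_i$ and induce $\beta$ and $\beta'$. Put $\phi=\psi_{\iota_0}$ and $\phi'=\psi_{\iota'_0}$. The two associated valued fields induce the same seminorm on $R$, so they embed over $R$ into a third one. After tilting that field, we may assume that $\iota_0$ and $\iota'_0$ have the same target $O$ and that $\phi\equiv\phi'$ modulo $\phi(\xi)$. After enlarging $O$, choose $\iota$ which agrees with $\iota_0$ on $B_0$ and induces $\beta_r$. Put $\psi=\psi_\iota$ and $O^\sharp=W(O)/\psi(\xi)$, and let $\mathfrak a\subset O^\sharp$ be the ideal of elements of absolute value $\le r$.

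By $(*)$, $\phi$ and $\psi$ agree as maps to $O^\sharp/\mathfrak a$. So $\phi(\xi)$ maps into $\mathfrak a$, and hence so do the elements $\psi(x_i)-\phi'(x_i)$. Write their classes as $[b_i]$ with $|b_i|\le r$. Let $\iota'$ agree with $\iota_0'$ on $B_0$ and send $z_i$ to $b_i$. By $(*)$ again, $\psi_{\iota'}$ and $\psi$ agree as maps to $O^\sharp$. Thus $\psi_{\iota'}(\xi)$ and $\psi(\xi)$ generate the same ideal, and $|\cdot|_{\iota'}=h(\beta,r)$. The seminorm induced by $\iota'$ on $B$ is at most $\beta'_r$. Step 2 gives $h(\beta,r)\le h(\beta',r)$, and equality follows by symmetry.
\end{proof}

\begin{coro}\label{acyclic}
Let $X\in\cC_S$ be proper and connected with quotient singularities. If $X$ lies over $k$, then $BH_*(X)$ is $\La$ in degree $0$. Otherwise $BH_*(X)=0$.
\end{coro}
\begin{proof}
For $R$ as in Theorem \ref{link}, proper base change gives $H^*_c(D(R))=H^*_c([0,1))=0$. Let $x\in X_k$ be a point with $\dim\cO_{X,x}>0$. Some finite \'etale local Galois extension of $\widehat\cO_{X,x}$ has the form $R^G$ with $R$ as in the theorem. Applying Lemma \ref{smith} twice, we get $H^*_c(D(\widehat\cO_{X,x}))=0$.

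Every point of $X^\an$ has a centre in $X_k$. Write $]T[$ for the set of points with centre in $T\subset X_k$. It is open if $T$ is closed, and $]x[\,=D(\widehat\cO_{X,x})$. If $\eta$ is a generic point of a closed set $T$, the complement of $]\eta[$ in $]T[$ is the directed union of the open sets $]T'[$, for $T'\subset T$ closed and $\eta\notin T'$. By noetherian induction $H^*_c(]T[)=0$ whenever $T$ does not contain the generic point of the normal scheme $X$. This proves the second assertion. For the first, note that the set of points centred at the generic point is a single point.
\end{proof}

\section{Log-Pairs and Alterations}\label{pairs}

\begin{defi}
A \emph{log-pair} $(X,D)$ of dimension $d$ consists of a regular projective $S$-scheme $X$ of pure dimension $d$ and divisors $D_1,\dots,D_r$ with union $D$, such that each $D_I=\bigcap_{i\in I}D_i$ is empty or regular of pure codimension $|I|$. We put $D_\emptyset=X$ and require one of the following.
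\begin{itemize}
\item $X$ lies over $k$. Then the pair and all sets $I$ are called \emph{vertical}.
\item $X$ is flat over $\cO_K$, and $X_k$ is as a set the union of some of the $D_i$. Then $I$ is \emph{vertical} if it contains one of these indices. The other $D_I$ are flat.
\end{itemize}
A flat pair is \emph{semistable} if $X$ is strictly semistable over $\cO_{K'}$ for a finite extension $K'/K$, which is required to contain $\mu_p$ if $\ch K=0$. A pair is \emph{good} if it is vertical or becomes semistable on a torsor under a finite group. A \emph{$G$-pair} is a vertical or semistable pair with an action over $S$ of a finite group $G$ preserving each $D_i$.
\end{defi}

The \emph{configuration complex} $C(X,D)$ has in degree $a$ the free abelian group on the connected components of the $D_I$ with $I$ vertical and $|I|=a$. Its differential is the alternating sum of the maps induced by inclusions, with the non-vertical terms omitted.

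A hypersurface section $H$ of $X$ is \emph{transversal} if adding it to the $D_i$ gives a log-pair. Transversal sections of arbitrarily large degree exist by the Bertini theorems of \cite{P} and \cite{JS3}; see \cite[Theorem 3.2]{KS1}. If $(X,D)$ is good, so is $(H,D\cap H)$.

\begin{lem}\label{config}
Let $(X,D)$ be a log-pair of dimension $d$.
\begin{enumerate}
\item If a finite group $G$ acts on $X$ over $S$ and preserves each $D_i$, then naturally $BH_*((X-D)/G)=H_*(C(X,D)_G\otimes\La)$.
\item If $H$ is transversal, then $BH_a(X-(D\cup H))=0$ for $a\ne d$. In degree $d$ this group is $\La^w$, with $w$ independent of $n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Resolve the extension by zero of $\La$ by the constant sheaves on the closed sets $D_I^\an/G$, and apply Corollary \ref{acyclic} to the schemes $D_I/G$.

(2) An ample divisor meets each connected smooth projective variety of positive dimension, and the intersection is connected if the dimension is at least two. So $C(H,D\cap H)\to C(X,D)$ is bijective in degrees $\le d-2$ and surjective in degree $d-1$. Its cone $C(X,D\cup H)$ therefore has homology only in its top degree $d$.
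\end{proof}

We need the following theorem of de Jong \cite{dJ}, with the equivariant semistable refinement due to Gabber \cite[Section 4.4]{Vi}, \cite[3.8 and 3.9]{Z}.

\begin{theo}\label{alter}
Let $Y$ be integral and projective over $S$, and let $U\subset Y$ be a dense open subset lying over $k$ or over $K$. There are an integral $G$-pair $(X,D)$ and a $G$-invariant alteration $X\to Y$ such that $X-D$ is the preimage of $U$ and $X/G\to Y$ is generically radicial.
\end{theo}

To get this form, one first makes $Y-U$ the support of a Cartier divisor by blowing up, and enlarges $K$ by a normal extension whose automorphism group is carried along. The $D_i$ are the $G$-orbits of components of the $G$-strict divisor.

Over a field we also need the alteration to be finite over the open part. This comes from de Jong's method; compare \cite{BS}.

\begin{lem}\label{refined}
Let $U$ be a model of a function field $F$ over $k$, and let $L_0/F$ be finite. There are a finite normal extension $L/F$ containing $L_0$, with group $G$, and a $G$-pair $(X,D)$ with function field $L$, such that $G$ acts freely on $X-D$ and $X-D$ is the normalization in $L$ of a dense affine open subset of $U$.
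\end{lem}
\begin{proof}
We use induction on the dimension; dimension zero is clear. We may take $L_0/F$ normal. Choose $k\subset F_0\subset F$ with $\mathrm{trdeg}(F/F_0)=1$. For a large finite normal extension $F_1/F_0$, the field $L_0F_1$ is the function field of a smooth projective geometrically connected curve $C$ over $F_1$. Mark all points of $C$ above a large finite set of places of $F/F_0$. We arrange that there are at least three marked geometric points, that their complement $C^\circ$ maps into $U$, and that $\Aut(L_0F_1/FF_1)$ acts freely on $C^\circ$. After enlarging $F_1$, the marked points are rational, and so is the $N$-torsion of the Jacobian for some $N\ge3$ invertible in $k$.

Spread this out over the normalization in $F_1$ of a small model $V$ of $F_0$, so that $C^\circ$ becomes the normalization of an affine open subset of $U$ and the action remains free. The induction hypothesis for $V$ and $F_1$ gives a field $F_2$ and a pair $(X_2,D_2)$. Put $L=L_0F_2$, and let $U'$ be the pullback of $C^\circ$ to $X_2-D_2$. It is the normalization in $L$ of an affine open subset of $U$. The group $G$ maps to $\Aut(F_2/F_0)$ with kernel inside $\Aut(L_0F_1/FF_1)$, so it acts freely on $U'$.

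The pointed curve has stable reduction at the generic points of $D_2$. By the extension theorem of \cite{dJO} and \cite{Mo} it extends uniquely, hence equivariantly, to a stable pointed curve over $X_2$. The total space is projective and log smooth over $k$, and the log structure is trivial exactly on $U'$. Apply the functorial resolution of log regular schemes \cite[Expos\'e VIII, 3.4]{ILO}, and then blow up the boundary strata in order of increasing dimension. The divisors created at the successive steps are regular and $G$-stable, and they form the required $G$-pair.
\end{proof}

\begin{prop}\label{lift}
Let $U$ be integral of dimension $d$, and smooth over $k$ or over a finite extension of $K$. After replacing $U$ by a dense affine open subset, the following hold.
\begin{enumerate}
\item The groups $BH_a(U)$ are finite. They vanish for $a>d$, and also for $a=0$ if $U$ lies over $K$.
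\item There are good pairs $(Z_m,D_m)$ of dimension $m=d+1,d,\dots$, each a transversal section of the preceding one, ending with $m=0$ over $k$ and with $m=1$ over $K$. With $U_m=Z_m-D_m$, there is a proper map $U_{d+1}\to U$ which induces isomorphisms on $BH_*$, and the maps $BH_m(U_m)\to BH_m(U)$ are surjective.
\end{enumerate}
\end{prop}
\begin{proof}
There is a $G$-pair $(X,D)$ with a proper map $(X-D)/G\to U$ inducing isomorphisms on $BH_*$. Over $k$ we take it from Lemma \ref{refined}. Over $K$ we use Theorem \ref{alter} and Lemma \ref{birational}. Now (1) follows from Lemma \ref{config}(1).

The Godeaux--Serre construction \cite[Section 20]{Se} gives a smooth projective curve $E$ over $S$ with geometrically connected fibres and a free $G$-action. Namely, let $G$ act on $\PP^N_S$ by a large multiple of the regular representation. Cut $\PP^N_S/G$ down to a smooth relative curve which avoids the image of the fixed loci, using \cite{P} if $k$ is finite, and take its preimage.

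Put $Z_{d+1}=(X\times_SE)/G$, with the divisors $(D_i\times_SE)/G$. The action on $X\times_SE$ is free, so this is a good pair. Its configuration complex is $C(X,D)_G$. Hence $BH_*(U_{d+1})\simeq BH_*(U)$ by Lemma \ref{config}(1). The surjectivity follows from Lemma \ref{config}(2).
\end{proof}

Every function field has a finite purely inseparable extension with a model as in Proposition \ref{lift}. By induction on the dimension, $BH_a(X)$ is therefore finite for all $X\in\cC_S$.

\section{Comparison Map}\label{comparison}

\begin{prop}\label{concentration}
If $F$ is a function field of dimension $d$, then $BH_a(F)=0$ for $a\neq d$.
\end{prop}
\begin{proof}
We may assume that the given class is defined on a model $U$ as in Proposition \ref{lift}. Unless part (1) applies, we have $a<d$ and the class comes from $U_a$. It vanishes outside the image of $U_a$, which is a proper closed subset.
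\end{proof}

So the niveau spectral sequence of $BH$ has a single row $BC(X)$, with terms $\bigoplus_{x\in X_{(a)}}BH_a(k(x))$, and $BH_a(X)=H_a(BC(X))$. In particular $BH_d(U)\subset BH_d(F)$ for every model $U$ of $F$.

\begin{prop}\label{gamma}
There is a unique family of maps $\gamma_F:H_d(F)\to BH_d(F)$, for function fields $F$ of all dimensions $d$, which is the identity of $\La$ for $d=0$, commutes with pushforward along finite extensions, and defines maps of complexes $\gamma:KC(X)\to BC(X)$. It commutes with the reductions $\La_{n+1}\to\La_n$.
\end{prop}
\begin{proof}
Assume that $\gamma$ has been constructed in dimensions $<d$, where $d\ge1$. Let $Y$ be a projective model with quotient singularities of a field $F'$ of dimension $d$, and let $\alpha\in H_d(F')$. Then $\gamma\partial\alpha$ is a cycle in $BC(Y)$. If $d=1$ and $Y$ lies over $k$, it has degree zero by (E1). By Corollary \ref{acyclic} there is a unique $\gamma_Y\alpha\in BH_d(F')$ with
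\[
\partial\gamma_Y\alpha=\gamma\partial\alpha .
\]
By uniqueness, $f_*\gamma_{Y_1}=\gamma_{Y_2}f_*$ for every alteration $f:Y_1\to Y_2$ between such models.

Given $F$, Theorem \ref{alter} provides such a $Y$ with $F'/F$ purely inseparable. We transport $\gamma_Y$ to $F$ by Lemma \ref{insep}. Any two choices of $Y$ are dominated by a third, so the resulting map $\gamma_F$ is independent of the choice. For a finite extension $L/F$ we can choose the model for $L$ to dominate the one for $F$, so $\gamma$ commutes with pushforward. Finally, $Y$ can be chosen to dominate any given projective model of $F$. Hence $\gamma_F$ commutes with the differentials on all projective models, and so on all models, the question being local. The remaining assertions follow from the uniqueness of $\gamma_Y\alpha$.
\end{proof}

For regular $U$ of pure dimension $d$ we also write $\gamma$ for the composite $H_d(U)\to KH_d(U)\to BH_d(U)$.

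\section{Lefschetz Condition}\label{lefschetz}

\begin{theo}\label{lef}
Let $(X,D)$ be a good pair of dimension $d$. There is a transversal hypersurface section $H$ such that, for $U=X-(D\cup H)$, the maps $\gamma:H_d(U,\La_n)\to BH_d(U,\La_n)$ have the following properties.
\begin{enumerate}
\item They are surjective. For a vertical pair this holds with every transversal $H$.
\item In case (H) they are injective.
\item In case (A), if the pair is vertical or semistable, their kernels have order bounded independently of $n$.
\end{enumerate}
\end{theo}

We first prove three lemmas.

\begin{lem}\label{artin}
Let $\ch K=0$ and $\mu_p\subset K$. Let $X$ be projective and strictly semistable over $\cO_K$ of relative dimension $e$, with special fibre $Y$. Let $H$ be a hypersurface section of large degree which is transversal to $Y$, and let $j$ be the inclusion of $X-H$. Then $H^a_Y(X,j_!\Z/p)=0$ for $a\le e$.
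\end{lem}
\begin{proof}
Put $T=H\cap Y$. We consider \'etale sheaves $\cF$ defined on both $Y$ and $T$, with a restriction map. Say that $\cF$ has \emph{level $q$} if the fibre of $R\Gamma(Y,\cF)\to R\Gamma(T,\cF)$ has no cohomology in degrees $<e-q$. Level $q$ implies level $q+1$.

The cohomology sheaves of $\Z/p$ with supports in the special fibre vanish in degrees $\le1$. In degree $q+1\ge2$ they are the sheaves of $p$-adic vanishing cycles $M^q$. So it suffices to show that $M^q$ has level $q$. Let $\omega^a$ be the logarithmic differentials of the special fibre over the log point, and let $B^a\subset Z^a\subset\omega^a$ be the exact and the closed forms. By Bloch--Kato and Hyodo \cite{BK}, \cite{Hy}, $M^q$ has a finite filtration with graded pieces among
\[
\omega^q_{\log},\quad\omega^{q-1}_{\log},\quad\omega^{q-1}/B^{q-1},\quad\omega^{q-1}/Z^{q-1},\quad\omega^{q-2}/Z^{q-2}.
\]
The filtration and these identifications are defined by symbols, so they are compatible with restriction to $H$.

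The scheme $Y$ is Cohen--Macaulay and $T$ has large degree. Thus $H^b(Y,\omega_Y^a(-mT))=0$ for $b<e$ and $m\ge1$. The sequences
\[
0\to\omega_T^{a-1}(-T)\to\omega^a_Y|_T\to\omega^a_T\to0
\]
give $H^b(T,\omega^a_T(-mT))=0$ for $a+b<e-1$ and $m\ge1$, by induction on $a$. The kernel of $\omega^a_Y\to\omega^a_T$ is an extension of $\omega_T^{a-1}(-T)$ by $\omega^a_Y(-T)$. Hence $\omega^a$ has level $a$. Now use the exact sequences
\begin{gather*}
0\to B^a\to Z^a\xrightarrow{C}\omega^a\to0,\qquad 0\to Z^a\to\omega^a\to B^{a+1}\to0,\\
0\to\omega^a_{\log}\to Z^a\xrightarrow{1-C}\omega^a\to0 .
\end{gather*}
Starting from $B^0=0$, they show that $B^a$, $Z^a$ and $\omega^a_{\log}$ have level $a$. So $\omega^a/B^a$ and $\omega^a/Z^a$ have level $a+1$, and all the graded pieces have level $q$.
\end{proof}

Over $\mathbb C$ and with rational coefficients, the next lemma is closely related to Schnell's theorem on the tube mapping \cite{Sc}.

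\begin{lem}\label{monodromy}
Let $X\subset\PP^N$ be smooth, connected and projective of dimension $c\ge1$ over an algebraically closed field of characteristic $p\ge0$. Let $H$ be the geometric generic hypersurface section of large degree $m$. Then the monodromy has no non-zero invariants on $H^c_c(X-H,\Z/\ell)$.
\end{lem}
\begin{proof}
\emph{Case $\ell\ne p$.} Let $P$ be the projective space of hypersurfaces of degree $m$, and let $q:\{(x,H):x\in X-H\}\to P$ be the projection. The fibres are smooth and affine, so $\cF=R^cq_!\Z/\ell$ is the lowest direct image. It is locally constant outside the dual variety $X^\vee$, which is irreducible.

The sheaf $\cF$ has no non-zero section over a general line. Indeed, the part of the source of $q$ over the line is an $\mathbb A^1$-bundle over $X-B$, where $B$ is the base locus. So the space of sections is $H^{c-2}_c(X-B,\Z/\ell)$. It vanishes because $X-B$ is a union of two affine open sets. Consequently no non-zero invariant extends to a section of $\cF$ outside a subset of codimension two.

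Suppose that $u\neq0$ is invariant. Then $X^\vee$ is a divisor, and $u$ does not extend over its geometric generic point $z$. The section $H_z$ has a single singular point, which is ordinary quadratic, so its vanishing cycles have rank one and lie in degree $c-1$ \cite[XV and XVII]{SGA7}. Hence $\cF_z$ embeds in the generic stalk with codimension at most one. The generic stalk is thus spanned by $\cF_z$ and $u$, and the inertia group at $z$ acts trivially. As $P$ is simply connected, the whole monodromy is trivial. Now all elements of $\cF_z$ are invariant and extend, so $\cF_z=0$ and the generic stalk has dimension one. This is absurd for large $m$: the Euler characteristic of $H$ tends to $\pm\infty$, while its Betti numbers outside degree $c-1$ stay bounded.

\smallskip
\emph{Case $\ell=p$.} Let $S_j$ be the space of forms of degree $j$ on $\PP^N$, put $M_j=H^0(X,\omega_X(j))$, and let $C:M_{pm}\to M_m$ be the Cartier operator. For large $m$ we have:
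\begin{itemize}
\item[(a)] $M_{j+1}=S_1M_j$ for $j\ge m-1$. For a point $x$ of $\PP^N$ over any extension field, with space of linear equations $I_x$, the quotient $M_{pm}/I_xM_{pm-1}$ is the fibre of $\omega_X(pm)$ at $x$.
\item[(b)] $C$ is surjective, and its kernel generates the sheaf $\omega_X(pm)$.
\end{itemize}
Indeed, (a) holds beyond the degrees of a finite presentation of $\bigoplus_{j\ge0}M_j$. Part (b) follows from Serre's theorems for the kernel of $F_*\omega_X\to\omega_X$, which contains the local generators $dt_1\wedge\dots\wedge dt_c$ of $\omega_X$.

Let $\mathcal R$ be the coordinate ring of the affine space $S_m$, and let $f\in S_m\otimes\mathcal R$ be the universal form. By Artin--Schreier theory, an invariant is an element $u\in H^c(X,\cO(-m))\otimes\mathrm{Frac}\,\mathcal R$ with $u=f^{p-1}u^p$. Suppose that $u\ne0$. Write $u=v/b$ in lowest terms, and view $v$ as a linear map $M_m\to\mathcal R$ by Serre duality. Put $\mu(t)=v(Ct)^p$ for $t\in M_{pm}$, and extend $\mu$ linearly over $\mathcal R$. The equation becomes
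\begin{equation}\label{AS}
b^{p-1}v(s)=\mu(f^{p-1}s)\qquad(s\in M_m).
\end{equation}
Comparing orders of vanishing at $f=0$, we see that $b$ is not constant. Let $z$ be a prime factor of $b$.

For $g\in S_m$ let $\partial_g$ be the derivative in the direction $g$. It kills the $p$-th powers $\mu(t)$. Applying $p-2$ such derivatives to \eqref{AS} and using (a), we find that $\mu(ft)=z\,w(t)$ with $w(t)\in\mathcal R$ for all $t\in M_{(p-1)m}$. One more derivative gives, over the fraction field of $\mathcal R/z$,
\[
\mu(gt)=\tau(g)\,w(t),\qquad\text{where }\tau(g)=\partial_gz .
\]
We work over this field from now on. By (b) we have $\mu\ne0$, and so $w\ne0$. Choose $y_0\in S_1$ and $t'\in M_{(p-1)m-1}$ with $w(y_0t')=1$. The functional $y\mapsto w(yt')$ on $S_1$ defines a point $x$ of $\PP^N$. For $y\in I_x$ and $g'\in S_{m-1}$ we have
\[
\tau(g'y)=\mu(g'yy_0t')=\tau(g'y_0)\,w(yt')=0 .
\]
Hence $\mu$ kills $I_xM_{pm-1}$, and by (a) it factors through the fibre of $\omega_X(pm)$ at $x$. But $\mu$ also kills the kernel of $C$, which spans this fibre by (b). So $\mu=0$, a contradiction.
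\end{proof}

\begin{lem}\label{weights}
In case (A), let $\ell=p$. Let $X$ be projective and strictly semistable over $\cO_K$ of dimension $d=e+1$, and let $H$ be a hypersurface section of large degree transversal to $X_k$. Put $U=(X-H)_K$. Then $|H_d(U,\La_n)|/|BH_d(U,\La_n)|$ is finite and bounded independently of $n$.
\end{lem}
\begin{proof}
Put $Y=X_K$ and $T=H_K$. Bars denote base change to a separable closure $K^s$, with Galois group $\Gamma$.

\smallskip
\emph{Step 1: Duality.} Put $(\delta,I)=(0,\mu_{p^n})$ if $\ch K=0$, and $(\delta,I)=(1,K^{s\times}/p^n)$ if $\ch K=p$. Then $I$ is an injective $\La$-module and $\mathrm{cd}_p\Gamma=2-\delta$. For a finite $\La[\Gamma]$-module $A$, the group $H^{2-\delta}(\Gamma,\Hom(A,I))$ is dual to $A^\Gamma$. By right exactness this reduces to permutation modules, where it is the computation of the Brauer group of a local field. We also have
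\begin{equation}\label{dual}
H^i(\bar Y,\La(d))\simeq\Hom\bigl(H^{2e+\delta-i}(\bar Y,\La),I\bigr),
\end{equation}
and likewise for $T$, with the Gysin maps dual to restriction. In characteristic zero this is Poincar\'e duality.

In characteristic $p$ one argues as follows. Let $N$ be a finite-dimensional $K^s$-space with a $p$-linear operator $F$. Then $F$ is nilpotent modulo $N^{F=1}\otimes K^s$. Put $C\lambda=C\circ\lambda\circ F$ for $\lambda\in\Hom(N,\Omega^1_{K^s})$. It follows that $1-C$ is surjective, with kernel $\Hom(N^{F=1},K^{s\times}/p)$. The absolute top forms of a function field over $K^s$ are a union of such spaces, given by bounding the poles. So $1-C$ is surjective on them, and the Gersten resolution of $W_n\Omega^d_{\bar Y,\log}$ has acyclic terms. The norms from closed points therefore define a trace $H^e(\bar Y,W_n\Omega^d_{\log})\to I$, compatible with Gysin maps, and hence the map \eqref{dual}. For $n=1$ it is bijective by Serre duality and the remark above, applied to $N=H^*(\bar Y,\cO)$. The general case follows by d\'evissage.

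Let $Q_n$ be the cokernel of $H^{e-1}(\bar Y,\La_n)\to H^{e-1}(\bar T,\La_n)$. We have $H^i_c(\bar U,\La)=0$ for $i<e$. By \eqref{dual} and the Gysin sequence, $H^i(\bar U,\La(d))$ vanishes for $i>e+\delta$, and for $i=e+\delta$ it is an extension of $\Hom(Q_n,I)$ by a quotient of $\Hom(H^e(\bar Y,\La_n),I)$. Thus, for a constant $c$,
\begin{equation}\label{bound}
|H_d(U,\La_n)|\le|Q_n^\Gamma|\cdot|H^e(\bar Y,\La_n)^\Gamma|\le c\,p^{nr},\qquad r=\dim Q^\Gamma+\dim H^e(\bar Y,\Q_p)^\Gamma,
\end{equation}
where $Q$ is the same cokernel with coefficients $\Q_p$.

\smallskip
\emph{Step 2: Weights.} We attach to $Y$ objects $D^i(Y)$ of an abelian category with two exact functors. The first, $V$, goes to representations of $\Gamma$ and sends $D^i(Y)$ to $H^i(\bar Y,\Q_p)$. The second goes to $(\varphi,N)$-modules and sends $D^i(Y)$ to the Hyodo--Kato cohomology of $X_k$. Let $m(D)$ be the multiplicity of the eigenvalue $1$ of $\varphi^{[k:\F_p]}$ on the $(\varphi,N)$-module of $D$. We will check that
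\begin{equation}\label{inv}
\dim V(D)^\Gamma\le m(D)\quad\text{for every quotient $D$ of $D^i(Y)$.}
\end{equation}
All this applies to $T$ as well.

If $\ch K=0$, take $D^i(Y)=H^i(\bar Y,\Q_p)$ among semistable representations, with the functor $D_{\mathrm{st}}$ \cite{Ts}. Then \eqref{inv} is clear.

If $\ch K=p$, let $\mathcal E^\dagger\subset\mathcal E$ be the bounded Robba ring and its $p$-adic completion. Take for $D^i(Y)$ the rigid cohomology over $\mathcal E^\dagger$ of Lazda and P\'al \cite{LP}. It is a $(\varphi,\nabla)$-module whose base change to $\mathcal E$ is crystalline cohomology. Over the Robba ring it is unipotent, and the corresponding $(\varphi,N)$-module is Hyodo--Kato cohomology \cite[Theorem 5.46]{LP}. Put $V(D)=(D\otimes W(K^{\mathrm{alg}})[1/p])^{\varphi=1}$, which is exact by the Dieudonn\'e--Manin theorem.

Let $D$ be as in \eqref{inv} and $v\in V(D)^\Gamma$. Then $v$ has coefficients in $W(K^{\mathrm{perf}})[1/p]$, and $D\otimes\mathcal E$ has a lattice stable under $\varphi$ and $\nabla$. Modulo any power of $p$, a high power of $\varphi$ sends a given element of $W(K^{\mathrm{perf}})$ into $\cO_{\mathcal E}$. So the equations $v=\varphi^jv$ show that $v\in D\otimes\mathcal E$. They also show that $\nabla v$ is infinitely divisible by $p$ in a lattice, hence zero. By Kedlaya's theorem \cite[Theorem 5.1]{Ke1}, horizontal $\varphi$-fixed elements of $D\otimes\mathcal E$ lie in $D$. This proves \eqref{inv}.

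Write $w_a$ for the rank of $BH_a(-,\Z_p)$. In the weight spectral sequence of Hyodo--Kato cohomology \cite{Mk}, \cite{Na}, the eigenvalue $1$ can occur only in weight zero \cite{KM}. That row consists of the groups $H^0$ of the strata of $X_k$. By Lemma \ref{config}(1) we get $m(D^i(Y))=w_{i+1}(Y)$, and likewise for $T$. The map $D^{e-1}(Y)\to D^{e-1}(T)$ is injective by the weak Lefschetz theorem. Applying \eqref{inv} to its cokernel and to $D^e(Y)$, we obtain
\[
r\le w_e(T)-w_e(Y)+w_d(Y)\le w_d(U).
\]
The last inequality comes from the exact sequence $0\to BH_d(Y)\to BH_d(U)\to BH_e(T)\to BH_e(Y)$. By Lemma \ref{config}(2) the order of $BH_d(U,\La_n)$ is $p^{nw_d(U)}$, and we conclude by \eqref{bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lef}]
For disjoint sets of indices $I,J$ put
\[
V_{I,J}=D_I-\Bigl(H\cup\bigcup_{j\in J}D_j\Bigr),\qquad c=d-|I|.
\]
We claim that $H_a(V_{I,\emptyset})=0$ for $a<c$. For vertical $I$ this is (E3). Let $D_I$ be flat. If $\ell\neq p$, the claim is Gabber's affine Lefschetz theorem; see \cite[Example 1.8]{KS1}. If $\ell=\ch K$, it holds because $\Omega^c_{\log}$ has a two-term resolution by coherent sheaves and $V_{I,\emptyset}$ is affine. If $\ell=p$ and $\ch K=0$, local duality \cite[II.1.8]{Mi} makes $H_a(V_{I,\emptyset})$ dual to $H^a(D_I,j_!\La)$ with supports in the special fibre. For $H$ of large degree this group vanishes by Lemma \ref{artin}, applied to the semistable covering, together with the Hochschild--Serre spectral sequence and d\'evissage.

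By (E2) and induction on $|J|$ we get $H_a(V_{I,J})=0$ for $a<c$. For $j\notin I\cup J$ we thus have a diagram with exact rows, commutative up to sign:
\[
\begin{CD}
@. H_c(V_{I,J})@>>>H_c(V_{I,J\cup j})@>>>H_{c-1}(V_{I\cup j,J})@>>>0\\
@. @VV\gamma V @VV\gamma V @VV\gamma V\\
0@>>>BH_c(V_{I,J})@>>>BH_c(V_{I,J\cup j})@>>>BH_{c-1}(V_{I\cup j,J})
\end{CD}
\]

(1) By the snake lemma it suffices to treat $V_{I,\emptyset}$. By Corollary \ref{acyclic}, $BH_c(V_{I,\emptyset})=0$ unless $I$ is vertical and $c\le1$. For $c=0$ the map $\gamma$ is bijective. For $c=1$ its target is the kernel of $\La[\pi_0(D_I\cap H)]\to\La[\pi_0(D_I)]$, and it is surjective by (E2).

(2) It suffices to find $H$ with $H_c(V_{I,\emptyset})=0$ whenever $c\ge1$, and we may take $\La=\Z/\ell$. This group is dual to the Galois invariants of $H^c_c(V_{I,\emptyset}\otimes\bar k,\Z/\ell)$. As $H$ varies in a dense open subset of the affine space of forms of a large degree, it is transversal and these geometric cohomology groups form local systems. By (H) there is a rational point of this open set at which the Galois group of $k$ surjects onto their monodromy groups. Now apply Lemma \ref{monodromy} to the geometric components of the $D_I$.

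(3) Suppose first that the pair is vertical or that $\ell\ne p$. The groups $H_d(U,\La_n)$ are finite. By (E3) they are the quotients $M/\ell^n$ of the finitely generated $\Z_\ell$-module $M=\varprojlim H_d(U,\La_n)$. The Lefschetz condition \cite[Theorem 3.5]{KS1} identifies $M\otimes\Q_\ell/\Z_\ell$ with $H_d(C(X,D\cup H)\otimes\Q_\ell/\Z_\ell)$. So $M$ has the rank $w$ of Lemma \ref{config}(2), and (3) follows from (1).

If the pair is semistable and $\ell=p$, the snake lemma reduces us to the generic fibres of the flat $V_{I,\emptyset}$. For these, (3) follows from (1) and Lemma \ref{weights} over $K'$.
\end{proof}

\section{Main Theorem}

\begin{theo}\label{main}
In cases (H) and (A), the map $\gamma:KC(X)\to BC(X)$ is an isomorphism of complexes for every $X\in\cC_S$.
\end{theo}
\begin{proof}
We show that $\gamma_F$ is bijective for every function field $F$ of dimension $d\ge1$. By Lemma \ref{insep} we may assume that $F$ has arbitrarily small models $U$ as in Proposition \ref{lift}. We use the notation of that proposition.

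\smallskip
\emph{Surjectivity.} A class in $BH_d(U)$ comes from $BH_d(U_d)$. By Theorem \ref{lef}(1), the restriction of this lift to the generic points of $U_d$ lies in the image of $\gamma$. Now push forward.

\smallskip
\emph{Injectivity in case (H).} Let $\alpha\in H_d(U)$ with $\gamma\alpha=0$. Here $U_{d+1}=(U'\times E)/G$, where $G$ acts freely on the smooth affine scheme $U'$ and $U'/G\to U$ is a universal homeomorphism. The geometric cohomology with compact support of $U'$ begins in degree $d$, and $E$ is geometrically connected. The K\"unneth and Hochschild--Serre spectral sequences give
\[
H^d_c(U)=H^d_c(U')^G=H^d_c(U'\times E)^G=H^d_c(U_{d+1}).
\]
So $H_d(U_{d+1})\simeq H_d(U)$. By (E3) for $U_{d+1}-U_d$, the class $\alpha$ lifts to some $\alpha'\in H_d(U_d)$.

The class $\gamma\alpha'$ vanishes in $BH_d(U_{d+1})=BH_d(U)$. Hence it is the boundary of a class in $BH_{d+1}(U_{d+1}-U_d)$. By Theorem \ref{lef}(1), that class comes from $H_{d+1}(U_{d+1}-U_d)$. Changing $\alpha'$ by a boundary, we may thus assume that $\gamma\alpha'=0$. By Theorem \ref{lef}(2), $\alpha'$ vanishes on a dense open subset of $U_d$. So $\alpha$ vanishes in $H_d(F)$.

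\smallskip
\emph{Injectivity in case (A).} For $V$ as in (E3), put $M(V)=\varprojlim_mH_d(V,\La_m)$. The transition maps are surjective by (E3). In the situation of Theorem \ref{lef}(1), Nakayama's lemma then shows that $M(V)\to BH_d(V,\Z_\ell)$ is surjective.

Let $\alpha\in H_d(U,\La_n)$ with $\gamma\alpha=0$, and lift it to $\tilde\alpha\in M(U)$. Then $\gamma\tilde\alpha=\ell^n\beta$ for some $\beta\in BH_d(U,\Z_\ell)$. As the groups $BH_d$ are finite, $\beta$ lifts to $BH_d(U_d,\Z_\ell)$. On the complement of a suitable $H$ this lift comes from $M(U_d-H)$. Shrink $U$ so that its preimage in $U_d$ avoids $H$ and is finite and flat over $U$. Taking the norm, we get $\beta'\in M(U)$ with $\gamma\beta'=\beta$. After replacing $\tilde\alpha$ by $\tilde\alpha-\ell^n\beta'$, we may assume that $\gamma\tilde\alpha=0$.

Apply Theorem \ref{alter} to this smaller $U$. We get a $G$-pair $(X,D)$ with function field $L$. Choose $H$ for it as in Theorem \ref{lef}, and let $\tilde\alpha_L\in M(X-(D\cup H))$ be the pullback of $\tilde\alpha$. For each $m$, the class $\gamma\tilde\alpha_L\in BH_d(L,\La_m)$ is $G$-invariant, and its pushforward is $[L:F]\gamma\tilde\alpha=0$. So it is killed by $|G|$. By Theorem \ref{lef}(3), $\tilde\alpha_L$ is a torsion element. Taking the norm, we find $j$ such that $\ell^j\tilde\alpha$ vanishes in $H_d(F,\La_m)$ for all $m$.

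For $m=n+j$ this says that $\alpha$ is in the kernel of
\[
H^{d+1}(F,\La_n(d))\to H^{d+1}(F,\La_{n+j}(d)).
\]
The groups $H^d(F,\La_m(d))$ are generated by symbols, by the theorems of Rost--Voevodsky \cite{Vo} and Bloch--Gabber--Kato \cite{BK}. So $H^d(F,\La_{n+j}(d))\to H^d(F,\La_j(d))$ is surjective, and the displayed map is injective. Hence $\alpha=0$ in $H_d(F)$.
\end{proof}

Decomposing $\Z/n$ into its primary parts, we obtain Theorem \ref{A}. In particular, for every variety $Y$ over a non-archimedean local field, $H_a(KC^{(1)}(Y,\Z/n))$ is the $a$-th Borel--Moore homology group of the usual Berkovich space of $Y$.

\section{Kato's Conjectures}

Theorem \ref{B} is the combination of Theorem \ref{main} and Corollary \ref{acyclic}. Over an imperfect Hilbertian field, note that the proof of Corollary \ref{acyclic} does not use perfectness. It remains to treat number rings, where we follow the reduction of \cite[Section 8]{KS1}.

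\begin{proof}[Proof of Theorem \ref{C}]
Let $\mathcal K$ be the cone of $KC^{(1)}(X_K)\to\bigoplus_vKC^{(1)}(X_{K_v})$, the sum being over all places of $K$. By Jannsen's results \cite{J}, recalled in \cite[Theorem 8.3 and its proof]{KS1}, the homology of $\mathcal K$ is the Kato homology of $X_K$ over the field $K$. Since $K$ is Hilbertian, Theorem \ref{main} identifies it with $BH_*(X_K)$.

For $v\in U$, the Kato complex of the fibre of $X$ over $v$ is a subcomplex of both $KC(X)$ and $KC(X_{\cO_v})$. Dividing by these subcomplexes shows that $\mathcal K$ is quasi-isomorphic to the cone of
\[
KC(X)[1]\to\bigoplus_{v\notin U}KC^{(1)}(X_{K_v})\oplus\bigoplus_{v\in U}KC(X_{\cO_v})[1].
\]
The last summand is a subcomplex of this cone, and the quotient computes $KH_*(X/U)$. Theorem \ref{main} over each $\cO_v$ now gives the long exact sequence.

If $X$ is proper and flat with quotient singularities, then so are the $X_{\cO_v}$, and $X_K$ has quotient singularities. Corollary \ref{acyclic} gives $BH_*(X_{\cO_v})=0$ for all $v\in U$, and then the asserted vanishing.

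For the finiteness we need $BH_*(X_{\cO_v})=0$ for almost all $v$, for arbitrary $X$. This is clear if $X_K$ is empty. By de Jong's Galois alterations \cite{dJ}, an integral flat $X$ is birational to the quotient of a regular projective flat $U$-scheme by a finite group. For such a quotient we have just proved the vanishing. The general case follows from the localization sequence by induction on the dimension.
\end{proof}

\end{document}
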